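\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs,esint,enumitem}
\usepackage[left=3.25cm,right=3.25cm,top=3cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}
\setlist[enumerate]{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathrm D}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\lebe}{\mathrm L}
\newcommand{\sobo}{\mathrm W}
\newcommand{\hold}{\mathrm C}
\newcommand{\bv}{\mathrm{BV}}
\newcommand{\ball}{\mathrm B}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lm}{\mathscr L}
\newcommand{\Hm}{\mathscr H}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

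\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Jumps, Cantor parts and singular sets]{Jumps, Cantor parts and the sharp size\\ of the singular set of $\bv$-minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For autonomous $\mu$-elliptic functionals of linear growth, we prove that all $\bv$-minimizers, including unbounded vectorial ones, belong to $\sobo^{1,1}$ if $\mu\leq3$. For $\mu>3$, the largest possible dimension of the singular set is $n-\frac{2}{\mu-1}$, and smooth data can force every minimizer to have both a jump and a Cantor part. For radially symmetric integrands, we characterize $\sobo^{1,1}$-regularity by the divergence of a single integral.
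\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Minimizers of the non-parametric area integral $\int_\Omega\sqrt{1+|\nabla u|^2}\dif x$ have to be sought among functions of bounded variation, but they turn out to be analytic in the interior \cite{Giusti}. We ask how much of this regularity is left for other convex integrands $F\colon\R^{N\times n}\to\R$ of \emph{linear growth}, that is, with
\begin{equation}\label{eq:growth}
c_1|z|-c_2\leq F(z)\leq c_3(1+|z|)\qquad\text{for all }z\in\R^{N\times n}
\end{equation}
and positive constants $c_1,c_2,c_3$. All integrands in this paper are convex and satisfy \eqref{eq:growth}. Moreover, $n\geq2$ and $N\geq1$ are arbitrary, and $\Omega\subset\R^n$ is a bounded Lipschitz domain.

Let $u_0\in\sobo^{1,1}(\Omega;\R^N)$. The integral $\int_\Omega F(\nabla u)\dif x$ need not attain its infimum on $u_0+\sobo^{1,1}_0(\Omega;\R^N)$. One therefore minimizes its relaxation
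\begin{equation}\label{eq:relaxed}
\begin{split}
\overline{\mathscr F}_{u_0}[u]\coloneqq\int_\Omega F(\nabla u)\dif x&+\int_\Omega F^\infty\Big(\frac{\mathrm d\D^su}{\mathrm d|\D^su|}\Big)\dif|\D^su|\\
&+\int_{\partial\Omega}F^\infty\big(\tr(u_0-u)\otimes\nu_{\partial\Omega}\big)\dif\Hm^{n-1}
\end{split}
\end{equation}
over $\bv(\Omega;\R^N)$. Here $F^\infty(z)\coloneqq\lim_{s\to\infty}F(sz)/s$ is the recession function, $\nu_{\partial\Omega}$ is the outer unit normal, and
\[
\D u=\nabla u\,\Lm^n+\D^su=\nabla u\,\Lm^n+\D^ju+\D^cu
\]
is the splitting of $\D u$ into its absolutely continuous, jump and Cantor parts. Minimizers of \eqref{eq:relaxed} are called \emph{$\bv$-minimizers}. They always exist, but need not be unique; see \cite{GMS,BilBook,BS}. The \emph{singular set} $\Sigma_u$ consists of those points of $\Omega$ which have no neighbourhood on which $u$ is of class $\hold^{1,\alpha}$ for all $0<\alpha<1$. It is relatively closed and carries $\D^su$. Our aim is to determine when $\D^su$ must vanish, which of its two parts can occur otherwise, and how large $\Sigma_u$ can be.

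\subsection{$\mu$-ellipticity and the main results}
Following Bildhauer and Fuchs \cite{BF02,BilBook}, an integrand $F\in\hold^2(\R^{N\times n})$ is called \emph{$\mu$-elliptic}, where $\mu>1$, if
\begin{equation}\label{eq:muell}
\lambda(1+|z|)^{-\mu}|\xi|^2\leq\langle\nabla^2F(z)\xi,\xi\rangle\leq\Lambda(1+|z|)^{-1}|\xi|^2\qquad\text{for all }z,\xi\in\R^{N\times n}
\end{equation}
with constants $0<\lambda\leq\Lambda$. The standard example is the real analytic, radially symmetric integrand
\begin{equation}\label{eq:model}
F_\mu(z)\coloneqq\int_0^{|z|}(|z|-s)(1+s^2)^{-\mu/2}\dif s.
\end{equation}
Up to an additive constant, $F_3$ is the area integrand.

By the work of Bildhauer \cite{Bil02,BilBook} and of Beck and Schmidt \cite{BS}, $\bv$-minimizers belong to $\sobo^{1,1}$ if $\mu<1+\frac2n$, and also if $\mu\leq3$ under an additional hypothesis of local boundedness. Beck, Gmeineder and Sch\"affner \cite{BGS} added the endpoint $\mu=n=2$ to the first range. They left open whether, in the vectorial case, this range can be enlarged even to $\mu<1+\frac2{n-1}$. As for the singular set, the partial regularity theorem of Anzellotti and Giaquinta \cite{AG} gives $\Lm^n(\Sigma_u)=0$ for every $\mu$. Dimension bounds have been obtained in ranges of $\mu$ where higher gradient integrability is available; see \cite{BGS} and, for non-autonomous integrands, \cite{FPS}.

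For $\mu>3$, minimizers with jumps were first found for integrands depending on $x$ \cite{GMS,BilBook}. Two autonomous examples appeared recently. De Filippis \cite{DF} considered $(1+|z|^p)^{1/p}$ with $p>2$, which satisfies \eqref{eq:muell} for $|z|\geq1$ with $\mu=p+1$. She constructed smooth data whose minimizer is H\"older continuous and of class $\sobo^{1,1}$, but has unbounded gradient along a hyperplane. Gmeineder \cite{Gme}, whose paper is our starting point, constructed for every $\mu>3$ a non-radial $\mu$-elliptic integrand on $\R^2$ and a discontinuous boundary datum for which one $\bv$-minimizer jumps across a line. Both examples give $\dim_{\Hm}\Sigma_u\geq n-1$. The paper \cite{Gme} leaves open whether Cantor parts can occur, whether regular boundary data restore $\sobo^{1,1}$-regularity, and whether radial symmetry does so.

Our main result answers these questions. It also removes the boundedness hypothesis for $\mu\leq3$ and determines the maximal dimension of $\Sigma_u$ for $\mu>3$.

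\begin{theorem}[Main Theorem]\label{thm:main}
Let $n\geq2$ and $N\geq1$.
\begin{enumerate}
\item\label{it:sob} If $F$ is $\mu$-elliptic with $1<\mu\leq3$, then every $\bv$-minimizer belongs to $\sobo^{1,1}(\Omega;\R^N)$.
\item\label{it:dim} If $F$ is $\mu$-elliptic with $\mu>2$, then every $\bv$-minimizer $u$ satisfies
\[
\Hm^{n-\frac2{\mu-1}}(\Sigma_u)=0.
\]
\item\label{it:smooth} Let $\mu>3$ and $F=F_\mu$. There are a bounded domain $\Omega$ with $\hold^\infty$-boundary and a datum $u_0\in\hold^\infty(\overline\Omega;\R^N)$ such that \emph{every} $\bv$-minimizer $u$ is bounded and satisfies
\[
\D^ju\neq0\qquad\text{and}\qquad\D^cu\neq0.
\]
\item\label{it:sharp} Let $\mu>3$ and $F=F_\mu$. On every bounded Lipschitz domain there is a datum $u_0$, with trace of class $\hold^{0,\beta}$ for all $0<\beta<\frac{\mu-3}{\mu-1}$, such that \emph{every} $\bv$-minimizer $u$ satisfies
\[
\D^cu\neq0\qquad\text{and}\qquad\dim_{\Hm}\Sigma_u=n-\frac2{\mu-1}.
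\]
\end{enumerate}
\end{theorem}

For radially symmetric integrands, the threshold can be located exactly. No assumption on second derivatives is needed for this.

\begin{theorem}[The radial dichotomy]\label{thm:radial}
Let $F=f(|\cdot|)\in\hold^1(\R^{N\times n})$ be strictly convex and of linear growth. Write $f'(\infty)\coloneqq\lim_{t\to\infty}f'(t)$ and
\[
\mathcal I(f)\coloneqq\int_0^\infty\sqrt{f'(\infty)-f'(t)}\dif t.
\]
\begin{enumerate}
\item\label{it:radpos} If $\mathcal I(f)=\infty$, then for all $\Omega$ and $u_0$, every $\bv$-minimizer belongs to $\sobo^{1,1}(\Omega;\R^N)$.
\item\label{it:radneg} If $\mathcal I(f)<\infty$, then the conclusion of Theorem \ref{thm:main}\ref{it:smooth} holds for $F$.
\end{enumerate}
\end{theorem}

For $(1+|z|^p)^{1/p}$ with $1<p<\infty$, the second alternative occurs precisely if $p>2$. For a finer example, let $a>0$ and
\[
f(0)=f'(0)=0,\qquad f''(t)=(1+t)^{-3}\log^{-a}(\mathrm e+t).
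\]
These integrands are $\mu$-elliptic for all $\mu>3$ and are not $3$-elliptic. Their $\bv$-minimizers are always of class $\sobo^{1,1}$ if $a\leq2$, whereas jumps and Cantor parts occur if $a>2$.

Theorem \ref{thm:main} has the following further consequences.

\begin{corollary}\label{cor:plane}
Let $F$ be $\mu$-elliptic with $1<\mu\leq3$. Then any two $\bv$-minimizers for the same datum differ by a constant. If moreover $n=2$ and $N=1$, then $\Sigma_u=\emptyset$ for every $\bv$-minimizer $u$.
\end{corollary}

The second assertion is known for $\mu<3$ \cite{BilBook}. The limit case $\mu=3$ is stated as open by Bildhauer and Fuchs \cite[Remark 1.4]{BF26}.

\begin{remark}
Theorem \ref{thm:radial} is an interior counterpart of a result of Beck, Bul\'i\v cek and Maringov\'a \cite{BBM}. Under further assumptions on $f$, they characterize solvability in the Lipschitz class, for all regular domains and data, by the condition $\int_1^\infty tf''(t)\dif t=\infty$. For the family \eqref{eq:model}, their threshold is $\mu=2$ and ours is $\mu=3$.
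\end{remark}

\subsection{Organization of the paper}
Background material and two elementary lemmas are collected in \S\ref{sec:prelim}. In \S\ref{sec:outline}, we compare our method with earlier ones and explain the origin of $\mathcal I(f)$. The $\sobo^{1,1}$-regularity assertions are proved in \S\ref{sec:sob}. The bound on the singular set and Corollary \ref{cor:plane} follow in \S\ref{sec:dim}, and \S\ref{sec:sing} contains the examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
Matrices $z=(z^\alpha_i)\in\R^{N\times n}$ carry the Euclidean inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$, and divergences are taken row by row. If $|\xi|=1$, then $P_\xi z\coloneqq z-\langle z,\xi\rangle\xi$. Open balls are denoted by $\ball_r(x)$, mean values with respect to $\Lm^n$ by $\fint$, and the image of a measure $m$ under a map $Y$ by $Y_\#m$. We put $s_+\coloneqq\max\{s,0\}$ and $\sgn0\coloneqq0$. The constants $c,C>0$ may change from line to line.

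\subsection{Functions of bounded variation and minimizers}
For $u\in\bv(\Omega;\R^N)$, we fix a Borel map $\xi_u$ with $|\xi_u|=1$ and $\D u=\xi_u|\D u|$. Thus $\nabla u=|\nabla u|\xi_u$ holds $\Lm^n$-a.e., and $\D^su=\xi_u|\D^su|$.

We use the chain rule, the coarea formula, the trace theorem and the Sobolev--Poincar\'e inequality on $\bv$ as presented in \cite[Chapter 3]{AFP}. From the same source, $|\D u|$ vanishes on $\Hm^{n-1}$-null sets, and $|\D^cu|$ vanishes on sets which are $\sigma$-finite for $\Hm^{n-1}$. The jump set $J_u$, which carries $\D^ju$, is of the latter kind.

Two density results are needed; see \cite[Theorem 2.56]{AFP} and \cite[\S2.4.3]{EG}. If $\nu$ is a finite positive Borel measure on $\R^n$, then
\begin{equation}\label{eq:dens1}
\sup_{r>0}r^{1-n}\nu(\ball_r(x))<\infty\qquad\text{for }\Hm^{n-1}\text{-a.e. }x.
\end{equation}
If $g\in\lebe^1_\loc(\Omega)$ and $0<d<n$, then
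\begin{equation}\label{eq:dens2}
\lim_{r\searrow0}r^d\fint_{\ball_r(x)}|g|\dif y=0\qquad\text{for }\Hm^{n-d}\text{-a.e. }x\in\Omega.
\end{equation}
From regularity theory, we take the following special case of \cite[Theorem 1.1]{AG}.

\begin{theorem}[Anzellotti--Giaquinta]\label{thm:AG}
Let $F\in\hold^2(\R^{N\times n})$ satisfy \eqref{eq:growth}, with $\nabla^2F$ positive definite everywhere. Let $u$ be a $\bv$-minimizer and $x_0\in\Omega$. If
\[
\lim_{r\searrow0}r^{-n}|\D u-p\Lm^n|(\ball_r(x_0))=0
\]
for some $p\in\R^{N\times n}$, then $x_0\notin\Sigma_u$.
\end{theorem}

A convex $F\in\hold^1(\R^{N\times n})$ with \eqref{eq:growth} satisfies $L\coloneqq\sup|\nabla F|<\infty$. Hence the \emph{stress} $\sigma\coloneqq\nabla F(\nabla u)$ is bounded. The next lemma contains two instances of Anzellotti's Euler equation \cite{Anz}.

\begin{lemma}\label{lem:EL}
Let $F\in\hold^1(\R^{N\times n})$ and let $u$ be a $\bv$-minimizer. Then $\Div\sigma=0$ in $\mathscr D'(\Omega;\R^N)$, and for all $\zeta\in\hold^\infty_c(\Omega)$ we have
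\begin{equation}\label{eq:EL}
\int_\Omega\zeta\langle\sigma,\nabla u\rangle\dif x+\int_\Omega\zeta F^\infty(\xi_u)\dif|\D^su|=-\int_\Omega\langle\sigma,u\otimes\nabla\zeta\rangle\dif x.
\end{equation}
\end{lemma}

\begin{proof}
Differentiate $\overline{\mathscr F}_{u_0}[u+\varepsilon\varphi]$ at $\varepsilon=0$, first for $\varphi\in\hold_c^\infty(\Omega;\R^N)$ and then for $\varphi=\zeta u$. The boundary term is constant, and the first term of \eqref{eq:relaxed} has derivative $\int_\Omega\langle\sigma,\nabla\varphi\rangle\dif x$ by dominated convergence. The singular term is constant in the first case. In the second case, it equals $\int_\Omega(1+\varepsilon\zeta)F^\infty(\xi_u)\dif|\D^su|$ for small $|\varepsilon|$.
\end{proof}

\subsection{Convex analysis}
For $F\in\hold^1(\R^{N\times n})$, consider the non-negative quantities
\begin{align*}
\E(w,z)&\coloneqq F(w)-F(z)-\langle\nabla F(z),w-z\rangle,\\
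\E^\infty(\xi,z)&\coloneqq\lim_{s\to\infty}s^{-1}\E(s\xi,z)=F^\infty(\xi)-\langle\nabla F(z),\xi\rangle,\\
\omega_F(t)&\coloneqq\min\{\E^\infty(\xi,z)\colon|\xi|=1,\ |z|\leq t\},\qquad t\geq0.
\end{align*}
The function $\omega_F$ is non-increasing, and
\begin{equation}\label{eq:omrad}
\omega_F(t)=f'(\infty)-f'(t)\qquad\text{if }F=f(|\cdot|).
\end{equation}
For $F\in\hold^2(\R^{N\times n})$ we have $\E^\infty(\xi,z)=\int_0^\infty\langle\nabla^2F(z+s\xi)\xi,\xi\rangle\dif s$. Therefore
\begin{equation}\label{eq:ommu}
\omega_F(t)\geq\frac{\lambda}{\mu-1}(1+t)^{1-\mu}\qquad\text{if $F$ is $\mu$-elliptic}.
\end{equation}
Both classes of integrands are covered by the hypothesis
\begin{equation}\label{eq:H}\tag{H}
\begin{gathered}
\text{$F$ is of class $\hold^1$ and radially symmetric, or}\\
\text{$F$ is of class $\hold^2$ and satisfies the upper bound in \eqref{eq:muell}.}
\end{gathered}
\end{equation}
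It will be used through the following cocoercivity estimate.

\begin{lemma}\label{lem:coco}
Assume \eqref{eq:H}. There is $c_F>0$ such that
\begin{equation}\label{eq:coco1}
\E(s\xi,z)\geq c_F\,s\,\big|P_\xi(\nabla F(z)-\nabla F(s\xi))\big|^2
\end{equation}
for all $s\geq0$, $|\xi|=1$ and $z\in\R^{N\times n}$. Moreover, for each $|\xi|=1$ there is $q_\xi\in\R^{N\times n}$ with
\begin{equation}\label{eq:coco2}
\E^\infty(\xi,z)\geq c_F\big|P_\xi(\nabla F(z)-q_\xi)\big|^2\qquad\text{for all }z\in\R^{N\times n}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $s>0$. Let first $F=f(|\cdot|)$ and put $q\coloneqq\nabla F(z)$. Then $|q|=f'(|z|)$ and $\langle q,z\rangle=|q||z|$. By convexity of $f$,
\begin{align*}
\E(s\xi,z)&=\big(f(s)-f(|z|)-f'(|z|)(s-|z|)\big)+s\big(|q|-\langle q,\xi\rangle\big)\\
&\geq\frac{s}{2L}\big(|q|^2-\langle q,\xi\rangle^2\big)=\frac s{2L}|P_\xi q|^2.
\end{align*}
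This is \eqref{eq:coco1}, since $P_\xi\nabla F(s\xi)=0$.

In the second case of \eqref{eq:H}, put $g\coloneqq\nabla F(s\xi)-\nabla F(z)$ and $\theta\coloneqq\min\{\frac1{4L},\frac1{2\Lambda}\}$. All points of the segment from $s\xi$ to $s\xi-\theta sg$ have norm at least $s/2$, so that $\nabla^2F\leq2\Lambda/s$ there. Taylor's formula for $\E(\cdot,z)$ gives
\[
0\leq\E(s\xi-\theta sg,z)\leq\E(s\xi,z)-\theta s|g|^2+\Lambda\theta^2s|g|^2\leq\E(s\xi,z)-\tfrac12\theta s|g|^2,
\]
and \eqref{eq:coco1} follows again.

For \eqref{eq:coco2}, choose $s_j\to\infty$ such that $\nabla F(s_j\xi)$ converges, and call the limit $q_\xi$. Then divide \eqref{eq:coco1} by $s=s_j$ and let $j\to\infty$.
\end{proof}

\section{Earlier methods and outline of the proofs}\label{sec:outline}

\subsection{Earlier approaches to regularity and to counterexamples}
The proofs in \cite{Bil02,BS,BGS} approximate a minimizer by more regular maps and bound their gradients in a space better than $\lebe^1$. The basic tool is a local bound for
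\begin{equation}\label{eq:second}
\int(1+|\nabla u|)^{-\mu}|\nabla^2u|^2\dif x.
\end{equation}
Higher integrability is then deduced either from Sobolev's inequality, which requires a small $\mu$, or from test maps containing $u$ as a factor, which requires a bound on $u$.

The examples in \cite{DF,Gme} start from one special solution whose gradient blows up on a hyperplane. In \cite{DF}, it is found by applying the Cauchy--Kovalevskaya theorem to a dual equation of Born--Infeld type. In \cite{Gme}, the integrand is designed so that variables separate. A jump is then added to the solution, and minimality is verified by means of the stress.

\subsection{Strategy of the proofs}
We do not aim for higher integrability, and we do not approximate. Proposition \ref{prop:key} is a finite difference version of the bound for \eqref{eq:second}. It holds for the minimizer itself, and it contains an additional term which couples $\D^su$ with the values of $\nabla u$ nearby.

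Heuristically, this term says that $\omega_F(|\nabla u|)\lesssim r^2$ at distance $r$ from a set carrying $\D^su$. Such a set is at least $(n-1)$-dimensional, so its $r$-neighbourhood has volume $\gtrsim r$. Taking $r\approx\sqrt{\omega_F(t)}$, we expect that
\[
\Lm^n(\{|\nabla u|>t\})\gtrsim\sqrt{\omega_F(t)}\qquad\text{whenever }\D^su\neq0.
\]
This is Theorem \ref{thm:tail}. The left-hand side is integrable in $t$ because $\nabla u\in\lebe^1$, which explains the role of $\mathcal I(f)$.

The same proposition shows that $(1+|\nabla u|^2)^{(2-\mu)/4}\in\sobo^{1,2}_\loc$. For $\mu>2$, a negative power of this function is integrable, and we estimate its zero set in the manner of Jiang and Lin \cite{JL}. A Caccioppoli inequality then excludes concentrations of $\D u$ at almost all other points, so that Theorem \ref{thm:AG} applies there.

For the examples, we never compute a minimizer. As in Finn's work on minimal surfaces \cite{Finn}, we compare with catenoid-type solutions. They are vertical along a sphere, and so no information is needed on that sphere. We iterate this comparison along spheres of radii $2^k$ which flatten to a hyperplane. The heights of the successive catenoids are summable if $\mathcal I(f)<\infty$. Consequently, boundary values which cross a level $t$ steeply enough force the corresponding level set of every minimizer to be flat. This condition can be imposed on all levels in a set of positive measure at once, and the coarea formula then yields jumps and Cantor parts.

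\section{Absence of the singular part}\label{sec:sob}

All our regularity results rest on the following estimate.

\begin{proposition}[Two-point estimate]\label{prop:key}
Assume \eqref{eq:H}, let $u$ be a $\bv$-minimizer, and let $U\Subset\Omega$ be open. There are $C>0$ and $0<r_0<\dist(U,\partial\Omega)$, which may depend on $u$, such that for all $0<r<r_0$
\begin{equation}\label{eq:key}
\begin{split}
&\int_U\fint_{\ball_r(x)}\E(\nabla u(x),\nabla u(y))\dif y\dif x\\
&\qquad+\int_U\fint_{\ball_r(x)}\E^\infty(\xi_u(x),\nabla u(y))\dif y\dif|\D^su|(x)\leq Cr^2.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Choose $\eta\in\hold_c^\infty(\Omega;[0,1])$ with $\eta=1$ on $U$. Put $\zeta\coloneqq\eta^2$ and $r_0\coloneqq\frac12\dist(\spt\eta,\partial\Omega)$, and let $0<r<r_0$. The constants below do not depend on $r$. We extend $\sigma$ and the function
\[
\gamma\coloneqq\langle\sigma,\nabla u\rangle-F(\nabla u)\in\lebe^1(\Omega)
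\]
by zero to $\R^n$.

\emph{Step 1. Choice of a kernel.} Let $s_n\coloneqq\Hm^{n-1}(\mathbb S^{n-1})$. For $0<|h|<r$, put
\[
\rho_r(h)\coloneqq\frac{|h|^{1-n}}{s_nr},\qquad\Gamma_r(h)\coloneqq\frac1{s_n}\int_{|h|}^rt^{1-n}\Big(1-\frac tr\Big)\dif t,
\]
and let both functions vanish for $|h|\geq r$. Then $\rho_r$ is an even probability density with $\rho_r\geq(n\Lm^n(\ball_r(0)))^{-1}$ on $\ball_r(0)$. Moreover, $\Gamma_r\in\sobo^{1,1}(\R^n)$, and a computation in polar coordinates gives
\begin{equation}\label{eq:kernel}
\Delta\Gamma_r=\rho_r-\delta_0,\qquad|\nabla\Gamma_r|\leq r\rho_r,\qquad\int\nabla\Gamma_r\dif h=0,\qquad\|\Gamma_r\|_{\lebe^1}=r^2\|\Gamma_1\|_{\lebe^1}.
\end{equation}
Put $\sigma_r\coloneqq\rho_r*\sigma$ and $S\coloneqq\Gamma_r*\sigma$. Since $\sigma$ is bounded, $\sigma_r$ is continuous and $S$ is of class $\hold^1$, with
\[
\Delta S=\sigma_r-\sigma,\qquad\|S\|_{\lebe^\infty}\leq Cr^2.
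\]
By Lemma \ref{lem:EL}, both $\sigma_r$ and $S$ are divergence free in a neighbourhood of $\spt\eta$. It suffices to prove that $\mathcal J\leq Cr^2$ for the finite quantity
\begin{align*}
\mathcal J\coloneqq{}&\int_\Omega\zeta(x)\int\rho_r(x-y)\,\E(\nabla u(x),\nabla u(y))\dif y\dif x\\
&+\int_\Omega\zeta(x)\int\rho_r(x-y)\,\E^\infty(\xi_u(x),\nabla u(y))\dif y\dif|\D^su|(x).
\end{align*}

\emph{Step 2. Use of the Euler equation.} We have $\E(w,\nabla u(y))=F(w)-\langle\sigma(y),w\rangle+\gamma(y)$, and hence
\[
\mathcal J=\int_\Omega\zeta F(\nabla u)\dif x+\int_\Omega\zeta F^\infty(\xi_u)\dif|\D^su|-\int_\Omega\zeta\langle\sigma_r,\mathrm d\D u\rangle+\int_\Omega\zeta\,(\rho_r*\gamma)\dif x.
\]
In the first two terms, we write $F(\nabla u)=\langle\sigma,\nabla u\rangle-\gamma$ and use \eqref{eq:EL}. For the third term, mollification of $\zeta u$ shows that $\int_\Omega\langle\sigma_r,\mathrm d\D(\zeta u)\rangle=0$, since $\sigma_r$ is continuous and divergence free. We obtain
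\begin{equation}\label{eq:Jid}
\mathcal J=\int_\Omega\langle\Delta S,u\otimes\nabla\zeta\rangle\dif x+\int_\Omega(\rho_r*\zeta-\zeta)\gamma\dif x.
\end{equation}
As $\rho_r$ is even, $|\rho_r*\zeta-\zeta|\leq Cr^2$. Thus the last integral is at most $Cr^2$.

Recall that $S\in\hold^1$ and $\Delta S\in\lebe^\infty$. By mollifying the compactly supported $\bv$-maps involved, we may integrate by parts twice:
\begin{align*}
\int_\Omega\langle\Delta S,u\otimes\nabla\zeta\rangle\dif x&=-\sum_k\int_\Omega\langle\partial_kS,\mathrm d\D_k(u\otimes\nabla\zeta)\rangle\\
&=-\int_\Omega Q\cdot\nabla\zeta\dif|\D u|+\sum_k\int_\Omega\langle S,\mathrm d\D_k(u\otimes\nabla\partial_k\zeta)\rangle,
\end{align*}
where
\[
Q_i(x)\coloneqq\sum_{\alpha,k}(\xi_u)^\alpha_k(x)\,\partial_kS^\alpha_i(x),\qquad i=1,\dots,n.
\]
The last sum of integrals is at most $C\|S\|_{\lebe^\infty}\|u\|_{\bv(\Omega)}\leq Cr^2$. By \eqref{eq:Jid}, $\nabla\zeta=2\eta\nabla\eta$ and the Cauchy--Schwarz inequality,
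\begin{equation}\label{eq:JQ}
\mathcal J\leq Cr^2+C\Big(\int_\Omega\zeta|Q|^2\dif|\D u|\Big)^{1/2}.
\end{equation}

\emph{Step 3. A pointwise bound for $Q$.} Fix $x\in\spt\eta$ and write $\xi=\xi_u(x)$. Decompose
\[
\partial_kS(x)=b_k\xi+T_k,\qquad\text{where }b_k\in\R\text{ and }T_k\coloneqq P_\xi\partial_kS(x).
\]
The equation $\Div S(x)=0$ means that $\sum_kb_k\xi^\alpha_k=-\sum_k(T_k)^\alpha_k$ for each $\alpha$. This eliminates the numbers $b_k$ from $Q$:
\[
Q_i(x)=\sum_{\alpha,k}\big(b_k\xi^\alpha_k\xi^\alpha_i+\xi^\alpha_k(T_k)^\alpha_i\big)=\sum_{\alpha,k}\big(\xi^\alpha_k(T_k)^\alpha_i-\xi^\alpha_i(T_k)^\alpha_k\big).
\]
By \eqref{eq:kernel}, we have $T_k=\int\partial_k\Gamma_r(x-y)P_\xi(\sigma(y)-q)\dif y$ for any $q\in\R^{N\times n}$. Hence \eqref{eq:kernel} and Jensen's inequality give
\begin{equation}\label{eq:Q}
|Q(x)|^2\leq Cr^2\int\rho_r(x-y)\big|P_\xi(\sigma(y)-q)\big|^2\dif y\qquad\text{for every }q\in\R^{N\times n}.
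\end{equation}

\emph{Step 4. Conclusion.} Choose $q=\sigma(x)$ in \eqref{eq:Q} and apply \eqref{eq:coco1} with $s=|\nabla u(x)|$. For $\Lm^n$-a.e.\ $x\in\spt\eta$, this yields
\[
|\nabla u(x)||Q(x)|^2\leq Cr^2\int\rho_r(x-y)\,\E(\nabla u(x),\nabla u(y))\dif y.
\]
Choosing $q=q_\xi$ and applying \eqref{eq:coco2} instead, we find for every $x\in\spt\eta$ that
\[
|Q(x)|^2\leq Cr^2\int\rho_r(x-y)\,\E^\infty(\xi_u(x),\nabla u(y))\dif y.
\]
Integrate the first inequality against $\zeta\Lm^n$ and the second against $\zeta|\D^su|$. Their sum is $\int_\Omega\zeta|Q|^2\dif|\D u|\leq Cr^2\mathcal J$. Now \eqref{eq:JQ} gives $\mathcal J\leq Cr^2+Cr\sqrt{\mathcal J}$, and therefore $\mathcal J\leq Cr^2$.
\end{proof}

We next show that a non-trivial singular part forces the absolutely continuous part to be large.

\begin{theorem}\label{thm:tail}
Assume \eqref{eq:H}, and let $u$ be a $\bv$-minimizer with $\D^su\neq0$. Then there is $c>0$ such that
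\begin{equation}\label{eq:tail}
\Lm^n(\{x\in\Omega\colon|\nabla u(x)|>t\})\geq c\sqrt{\omega_F(t)}\qquad\text{for all }t\geq0.
\end{equation}
In particular, if $\int_0^\infty\sqrt{\omega_F(t)}\dif t=\infty$, then every $\bv$-minimizer belongs to $\sobo^{1,1}(\Omega;\R^N)$.
\end{theorem}

\begin{proof}
Since $|\D^su|$ vanishes on $\Hm^{n-1}$-null sets, \eqref{eq:dens1} shows that $\sup_{r>0}r^{1-n}|\D^su|(\ball_r(x))$ is finite for $|\D^su|$-a.e.\ $x$. Hence there are an open set $U\Subset\Omega$ and a Borel set $A\subset U$ with $m\coloneqq|\D^su|(A)>0$ on which this supremum is bounded. Put
\[
g_r(y)\coloneqq\frac{|\D^su|(A\cap\ball_r(y))}{\Lm^n(\ball_r(y))},\qquad0<r<r_0,
\]
with $r_0$ as in Proposition \ref{prop:key}. A ball of radius $r$ which meets $A$ lies in a ball of radius $2r$ centred in $A$. Therefore $g_r\leq M/r$ for some constant $M$. By Fubini's theorem, the definition of $\omega_F$ and \eqref{eq:key},
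\[
\int_\Omega g_r\dif y=m\qquad\text{and}\qquad\int_\Omega\omega_F(|\nabla u|)\,g_r\dif y\leq C_1r^2
\]
for some constant $C_1$. It suffices to consider $t$ with $\omega_F(t)>0$. Splitting the first integral according to whether $|\nabla u|\leq t$ or not, we get
\[
m\leq\frac{C_1r^2}{\omega_F(t)}+\frac Mr\,\Lm^n(\{|\nabla u|>t\}).
\]
Fix $\theta>0$ with $C_1\theta^2\leq m/2$ and $\theta\sqrt{\omega_F(0)}<r_0$. The choice $r=\theta\sqrt{\omega_F(t)}$ then gives \eqref{eq:tail} with $c=m\theta/(2M)$.

Integrating \eqref{eq:tail}, we obtain $c\int_0^\infty\sqrt{\omega_F}\dif t\leq\|\nabla u\|_{\lebe^1(\Omega)}<\infty$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}\ref{it:sob} and \ref{thm:radial}\ref{it:radpos}]
Hypothesis \eqref{eq:H} holds in both cases, and $\int_0^\infty\sqrt{\omega_F}\dif t=\infty$ by \eqref{eq:ommu} and \eqref{eq:omrad}, respectively. Hence Theorem \ref{thm:tail} applies.
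\end{proof}

\section{The size of the singular set}\label{sec:dim}

In this section, $F$ is $\mu$-elliptic with $\mu>2$, and $u$ is a $\bv$-minimizer. We use the bounded map
\[
V\colon\R^{N\times n}\to\R\times\R^{N\times n},\qquad V(z)\coloneqq(1+|z|^2)^{-\mu/4}(1,z),
\]
which satisfies $|V(z)|=(1+|z|^2)^{(2-\mu)/4}$ and $|\nabla V(z)|\leq C(1+|z|)^{-\mu/2}$.

\begin{lemma}\label{lem:V}
The map $v\coloneqq V(\nabla u)$ belongs to $\sobo^{1,2}_\loc(\Omega;\R\times\R^{N\times n})$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and \eqref{eq:muell},
\begin{align*}
|V(w)-V(z)|^2&\leq C|w-z|^2\int_0^1(1+|z+s(w-z)|)^{-\mu}\dif s\\
&\leq C\langle\nabla F(w)-\nabla F(z),w-z\rangle=C\big(\E(w,z)+\E(z,w)\big).
\end{align*}
Let $U'\Subset U\Subset\Omega$ be open, and let $r$ be so small that \eqref{eq:key} holds and $\ball_r(x)\subset U$ for all $x\in U'$. Let $\phi_r$ be a standard mollifier supported in $\ball_r(0)$. Since $\nabla\phi_r$ has integral zero,
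\begin{align*}
\int_{U'}|\nabla(\phi_r*v)|^2\dif x&\leq\frac C{r^2}\int_{U'}\fint_{\ball_r(x)}|v(x)-v(y)|^2\dif y\dif x\\
&\leq\frac C{r^2}\int_U\fint_{\ball_r(x)}\E(\nabla u(x),\nabla u(y))\dif y\dif x\leq C.
\end{align*}
In the second step, we interchanged $x$ and $y$ in one of the two terms. Now let $r\searrow0$.
\end{proof}

As $V$ is bounded, Lemma \ref{lem:V} alone does not exclude concentrations of $\D u$. These are dealt with by the next lemma.

\begin{lemma}\label{lem:regular}
Let $x_0\in\Omega$ and $p\in\R^{N\times n}$ be such that
\[
\varepsilon(r)\coloneqq\Big(\fint_{\ball_r(x_0)}|\sigma-\nabla F(p)|^n\dif x\Big)^{1/n}\to0\qquad\text{as }r\searrow0.
\]
Then $x_0\notin\Sigma_u$.
\end{lemma}

\begin{proof}
Write $\sigma_0\coloneqq\nabla F(p)$. For $\ball_r\coloneqq\ball_r(x_0)\Subset\Omega$, put
\[
e(r)\coloneqq\frac{|\D u-p\Lm^n|(\ball_r)}{\Lm^n(\ball_r)}.
\]
Let $a$ be the affine map with $\nabla a=p$ and $\int_{\ball_r}(u-a)\dif x=0$. Choose $\zeta\in\hold_c^\infty(\ball_r;[0,1])$ with $\zeta=1$ on $\ball_{r/2}$ and $|\nabla\zeta|\leq4/r$. From \eqref{eq:EL}, we subtract the identities $\int\langle\sigma,\nabla(\zeta a)\rangle\dif x=0$ and $\int\langle\sigma_0,\mathrm d\D(\zeta(u-a))\rangle=0$. This gives
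\[
\int\zeta\langle\sigma-\sigma_0,\nabla u-p\rangle\dif x+\int\zeta\,\E^\infty(\xi_u,p)\dif|\D^su|=-\int\langle\sigma-\sigma_0,(u-a)\otimes\nabla\zeta\rangle\dif x.
\]
By the H\"older and Sobolev--Poincar\'e inequalities, the right-hand side is at most
\[
C\varepsilon(r)\|u-a\|_{\lebe^{n/(n-1)}(\ball_r)}\leq C\varepsilon(r)\,|\D u-p\Lm^n|(\ball_r).
\]
On the left-hand side, \eqref{eq:ommu} and \eqref{eq:muell} provide $c_p>0$ such that $\E^\infty(\xi_u,p)\geq c_p$ and
\[
\langle\nabla F(p+z)-\sigma_0,z\rangle\geq\lambda|z|\int_0^{|z|}(1+|p|+s)^{-\mu}\dif s\geq c_p\min\{|z|,|z|^2\}.
\]
Let $0<\delta<1$. Since $|z|\leq\delta+\delta^{-1}\min\{|z|,|z|^2\}$, we arrive at
\[
e(r/2)\leq\delta+C\delta^{-1}\varepsilon(r)e(r),
\]
with $C$ independent of $r$ and $\delta$. Thus there is $r_\delta>0$ such that $e(r/2)\leq\delta+\frac12e(r)$ for all $r\leq r_\delta$. As $e$ is bounded on $[r_\delta/2,r_\delta]$, iteration yields $\limsup_{r\searrow0}e(r)\leq2\delta$. Hence $e(r)\to0$, and Theorem \ref{thm:AG} applies.
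\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:dim}]
Put $d\coloneqq\frac2{\mu-1}\in(0,2)$. By Lemma \ref{lem:V} and \eqref{eq:dens2}, $\Hm^{n-d}$-a.e.\ $x_0\in\Omega$ satisfies
\begin{equation}\label{eq:good}
\lim_{r\searrow0}r^d\fint_{\ball_r(x_0)}\Big(|\nabla v|^2+\sqrt{1+|\nabla u|^2}\Big)\dif x=0.
\end{equation}
We show that no such point lies in $\Sigma_u$.

By Poincar\'e's inequality, the mean oscillation of $v$ on $\ball_r(x_0)$ is $o(r^{1-d/2})$. Since $d<2$, summation over dyadic radii shows that the mean values of $v$ converge to some $v_0$ as $r\searrow0$, and that
\begin{equation}\label{eq:rate}
\fint_{\ball_r(x_0)}|v-v_0|\dif x=o(r^{1-d/2}).
\end{equation}
Suppose that $v_0=0$. Note that $\sqrt{1+|\nabla u|^2}=|v|^{-2/(\mu-2)}$ and $(1-\frac d2)\frac2{\mu-2}=d$. Jensen's inequality and \eqref{eq:rate} then give
\[
r^d\fint_{\ball_r(x_0)}\sqrt{1+|\nabla u|^2}\dif x\geq\Big(r^{d/2-1}\fint_{\ball_r(x_0)}|v|\dif x\Big)^{-\frac2{\mu-2}}\to\infty,
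\]
which contradicts \eqref{eq:good}. Hence $v_0\neq0$.

By \eqref{eq:rate}, $v_0$ lies in the closure of $V(\R^{N\times n})$, which is $V(\R^{N\times n})\cup\{0\}$. Thus $v_0=V(p)$ for some $p$. The inverse of $V$ is given by $(t,y)\mapsto y/t$ and is continuous at $V(p)$. It follows from \eqref{eq:rate} that $\sigma$ has the approximate limit $\nabla F(p)$ at $x_0$. Since $\sigma$ is bounded, the hypothesis of Lemma \ref{lem:regular} is satisfied, and so $x_0\notin\Sigma_u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Since $F$ is also $3$-elliptic, we may assume that $\mu=3$. By strict convexity of $F$, the approximate gradients of two $\bv$-minimizers for the same datum agree a.e. Both minimizers belong to $\sobo^{1,1}$ by Theorem \ref{thm:main}\ref{it:sob}, and so they differ by a constant.

Now let $n=2$, $N=1$ and $x_0\in\Omega$. By Theorem \ref{thm:main}\ref{it:dim}, $\Hm^1(\Sigma_u)=0$. The image of $\Sigma_u$ under $x\mapsto|x-x_0|$ is thus a null set, and there is a disc $\ball\Subset\Omega$ centred at $x_0$ with $\partial\ball\cap\Sigma_u=\emptyset$. In a neighbourhood of $\partial\ball$, the function $u$ is of class $\hold^1$ with $|\nabla u|\leq M$ for some $M$. For all small $h\in\R^2$, the function
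\[
\varphi\coloneqq\big(u(\cdot+h)-u-M|h|\big)_+\in\sobo^{1,1}(\ball)
\]
therefore has compact support in $\ball$. Both $\sigma$ and $\sigma(\cdot+h)$ are bounded and divergence free in $\ball$, so that
\[
\int_{\ball\cap\{\varphi>0\}}\langle\sigma(x+h)-\sigma(x),\nabla u(x+h)-\nabla u(x)\rangle\dif x=0.
\]
Strict convexity gives $\nabla\varphi=0$, and hence $\varphi=0$. As $h$ was arbitrary, $|\nabla u|\leq M$ a.e.\ in $\ball$.

By Lemma \ref{lem:V}, we now have $u\in\sobo^{2,2}_\loc(\ball)$. Each $\partial_ku$ solves the uniformly elliptic equation $\Div(\nabla^2F(\nabla u)\nabla\partial_ku)=0$ in $\ball$, and is continuous by the De Giorgi--Nash theorem. Theorem \ref{thm:AG} gives $x_0\notin\Sigma_u$.
\end{proof}

\section{Construction of singular minimizers}\label{sec:sing}

From now on, $F=f(|\cdot|)$ is as in Theorem \ref{thm:radial}, with $\mathcal I(f)<\infty$. After multiplying $F$ by a constant, we may assume that $f'(\infty)=1$, so that $F^\infty=|\cdot|$.

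It suffices to treat $N=1$. Indeed, let $u=(u^1,u')$ be a $\bv$-minimizer for a datum of the form $(u_0,0,\dots,0)$. Replacing $u'$ by zero increases none of the three terms in \eqref{eq:relaxed}, so by minimality it leaves each of them unchanged. As $f$ is strictly increasing, this forces $\nabla u'=0$, $\D^su'=0$ and $\tr u'=0$. Hence $u'=0$, and $u^1$ is a scalar $\bv$-minimizer for $u_0$.

\subsection{Catenoids and flat level sets}
The function $\omega_F=1-f'$ is a decreasing homeomorphism from $[0,\infty)$ onto $(0,1]$. Let $\kappa$ be its inverse, extended by zero to $(1,\infty)$, and put
\begin{equation}\label{eq:Psi}
\Psi(d)\coloneqq\int_0^d\kappa(s^2)\dif s=\int_0^\infty\min\big\{d,\sqrt{\omega_F(t)}\big\}\dif t,\qquad d\geq0.
\end{equation}
Because $\mathcal I(f)<\infty$, the function $\Psi$ is finite, continuous, non-decreasing and concave, with $\Psi(0)=0$. An integral of the same kind governs the one-dimensional non-autonomous example of Giaquinta, Modica and Sou\v cek \cite[Example 3.2]{GMS}.

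Given a ball $\ball=\ball_R(c)$, we define for $|x-c|>R$
\[
v_\ball(x)\coloneqq\int_R^{|x-c|}\kappa\Big(1-\frac{R^{n-1}}{\varrho^{n-1}}\Big)\dif\varrho,\qquad\tau(x)\coloneqq-R^{n-1}\frac{x-c}{|x-c|^n}.
\]
The integrand is at most $\kappa(1-R/\varrho)$. The substitution $s^2=1-R/\varrho$ thus gives
\begin{equation}\label{eq:catheight}
v_\ball(x)\leq\frac{2|x-c|^2}R\int_0^{\sqrt{1-R/|x-c|}}s\,\kappa(s^2)\dif s<\infty.
\end{equation}
Outside $\overline\ball$, the function $v_\ball$ is of class $\hold^1$, and
\[
\nabla F(-\nabla v_\ball)=\tau,\qquad\Div\tau=0,\qquad|\tau|<1.
\]
The following comparison principle needs no hypothesis on $\Omega\cap\partial\ball$. It is a version for $\bv$-minimizers of a classical device; see Finn \cite{Finn} and Concus and Finn \cite{CF}.

\begin{lemma}\label{lem:compare}
Let $u$ be a $\bv$-minimizer for the datum $u_0$. Let $\ball=\ball_R(c)$, $t\in\R$ and $h>0$. Suppose that
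\[
\tr u_0\leq t\quad\Hm^{n-1}\text{-a.e. on }\partial\Omega\setminus\overline\ball,\qquad u\leq t\quad\text{a.e. on }\{x\in\Omega\setminus\overline\ball\colon v_\ball(x)\geq h\}.
\]
Then $u\leq t+h$ a.e.\ on $\Omega\setminus\overline\ball$.
\end{lemma}

\begin{proof}
Put $O\coloneqq\R^n\setminus\overline\ball$. The function $w\coloneqq t+(h-v_\ball)_+$ is locally Lipschitz on $O$. By hypothesis, $v_\ball<h$ holds a.e.\ on $G\coloneqq\{x\in\Omega\cap O\colon u(x)>w(x)\}$. Therefore
\begin{equation}\label{eq:tauG}
\nabla F(\nabla w)=\tau\qquad\text{a.e. on }G.
\end{equation}
Fix $T\in\hold^1(\R;[0,1])$ with $T=0$ on $(-\infty,0]$ and $0<T'\leq1$ on $(0,\infty)$. Define $\psi\in\bv_\loc(O)$ by $\psi\coloneqq T(u-w)$ on $\Omega\cap O$ and $\psi\coloneqq0$ on $O\setminus\Omega$. For $j\in\mathbb N$, put
\[
\zeta_j(x)\coloneqq\min\big\{1,\big(j(|x-c|-R)-1\big)_+\big\},\qquad\varphi_j\coloneqq\zeta_j\psi\in\bv(\R^n).
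\]
By the chain rule, $\D^s\varphi_j=\theta_j\D^su$ in $\Omega$ for a Borel function $0\leq\theta_j\leq1$. Since $w\geq t$, the inner trace of $\varphi_j$ on $\partial\Omega$ satisfies $0\leq\tr\varphi_j\leq(\tr u-\tr u_0)_+$. Hence, for $0<\varepsilon<1$, passing from $u$ to $u-\varepsilon\varphi_j$ lowers the sum of the last two terms in \eqref{eq:relaxed} by exactly
\[
\varepsilon|\D^s\varphi_j|(\Omega)+\varepsilon\int_{\partial\Omega}\tr\varphi_j\dif\Hm^{n-1}=\varepsilon|\D^s\varphi_j|(\R^n).
\]
Using minimality, dividing by $\varepsilon$ and letting $\varepsilon\searrow0$, we find
\[
\int_\Omega\langle\sigma,\nabla\varphi_j\rangle\dif x+|\D^s\varphi_j|(\R^n)\leq0.
\]
On the other hand, $\int_O\langle\tau,\mathrm d\D\varphi_j\rangle=0$, because $\varphi_j$ has compact support in $O$. Subtracting, we obtain
\begin{equation}\label{eq:comp}
\begin{split}
\int_G\zeta_jT'(u-w)\langle\sigma-\tau,\nabla u-\nabla w\rangle\dif x&+\int_O\zeta_j(1-|\tau|)\dif|\D^s\psi|\\
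&\leq\int_\Omega\psi\langle\tau-\sigma,\nabla\zeta_j\rangle\dif x.
\end{split}
\end{equation}
The gradient $\nabla\zeta_j$ vanishes a.e.\ outside $A_j\coloneqq\{R+\frac1j<|x-c|<R+\frac2j\}$, and it equals $-j\tau/|\tau|$ in $A_j$. Since $|\sigma|\leq1$, we have $\langle\tau-\sigma,\nabla\zeta_j\rangle\leq j(1-|\tau|)\leq C$ on $\Omega\cap A_j$, with $C$ independent of $j$. The right-hand side of \eqref{eq:comp} is thus at most $C\Lm^n(A_j)$, which tends to zero.

By \eqref{eq:tauG}, both integrands on the left-hand side are non-negative. As $\zeta_j\nearrow1$ on $O$, strict convexity gives $\nabla u=\nabla w$ a.e.\ on $G$, and $|\tau|<1$ gives $\D^s\psi=0$ in $O$. Hence $\D\psi=0$ in $O$. Since $n\geq2$, the set $O$ is connected, and $\psi$ vanishes outside a bounded set. We conclude that $\psi=0$, that is, $u\leq w\leq t+h$ a.e.\ on $\Omega\cap O$.
\end{proof}

We now iterate Lemma \ref{lem:compare}. Put $C_\Omega\coloneqq64(1+\diam\Omega)$. A pair $(y,t)\in\R^2$ is called \emph{steep} for $u_0$ if the hyperplane $\{x_n=y\}$ meets $\Omega$ and
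\begin{equation}\label{eq:steep}
\sgn(x_n-y)\,(\tr u_0(x)-t)\geq C_\Omega\Psi(|x_n-y|)\qquad\text{for }\Hm^{n-1}\text{-a.e. }x\in\partial\Omega.
\end{equation}

\begin{proposition}[Flat level sets]\label{prop:flat}
Let $(y,t)$ be steep for $u_0$. Then every $\bv$-minimizer $u$ satisfies
\[
u\leq t\quad\text{a.e. on }\Omega\cap\{x_n<y\},\qquad u\geq t\quad\text{a.e. on }\Omega\cap\{x_n>y\}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Normalization.} Pick $x_0\in\Omega\cap\{x_n=y\}$ and put $\ell\coloneqq2(1+\diam\Omega)$. Minimality is preserved when $u$ is replaced by $\ell^{-1}(u(x_0+\ell\,\cdot)-t)$, by $-u$, or by its reflection in a hyperplane, if the domain and the datum are transformed accordingly. Note that $C_\Omega=32\ell$ and $\Psi(\ell d)\geq\Psi(d)$. Both assertions thus reduce to the following claim: if $\overline\Omega\subset\ball_{1/2}(0)$ and
\begin{equation}\label{eq:normal}
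\tr u_0\leq-32\Psi(x_n)\qquad\Hm^{n-1}\text{-a.e. on }\partial\Omega\cap\{x_n>0\},
\end{equation}
then $u\leq0$ a.e.\ on $\Omega\cap\{x_n>0\}$.

\emph{Step 2. The spheres.} For $k\geq0$, put
\[
a_k\coloneqq\sqrt{4^k-1},\qquad c_k\coloneqq-a_ke_n,\qquad\ball^k\coloneqq\ball_{2^k}(c_k),\qquad\Omega_k\coloneqq\Omega\setminus\overline{\ball^k}.
\]
We have
\begin{equation}\label{eq:spheres}
|x-c_k|^2-4^k=2a_kx_n-(1-|x|^2).
\end{equation}
Consequently, $\Omega_0=\emptyset$ and $\bigcup_k\Omega_k=\Omega\cap\{x_n>0\}$. Moreover, for $k\geq1$,
\begin{equation}\label{eq:geom}
x_n>2^{-k-2}\quad\text{on }\overline\Omega\setminus\overline{\ball^k},\qquad|x-c_k|^2\leq4^k+2\quad\text{on }\Omega_k\setminus\Omega_{k-1}.
\end{equation}
The first bound holds because $2a_kx_n>\frac34$ on the set in question. For $k=1$, the second follows from \eqref{eq:spheres} and $2a_1x_n\leq\sqrt3$. For $k\geq2$, it follows from \eqref{eq:spheres} and $2a_kx_n\leq6a_{k-1}x_n\leq3(1-|x|^2)$.

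\emph{Step 3. The heights.} For $k\geq1$, put
\[
h_k\coloneqq4\cdot2^k\int_0^{2^{-k}}s\,\kappa(s^2)\dif s>0.
\]
On $\Omega_k\setminus\Omega_{k-1}$, \eqref{eq:geom} gives $|x-c_k|^2\leq\frac32\cdot4^k$ and
\[
1-\frac{2^k}{|x-c_k|}\leq\frac{|x-c_k|^2-4^k}{2\cdot4^k}\leq4^{-k}.
\]
Hence, by \eqref{eq:catheight},
\begin{equation}\label{eq:vk}
v_{\ball^k}<h_k\qquad\text{on }\Omega_k\setminus\Omega_{k-1}.
\end{equation}
The sum of all $2^j$ with $j\geq1$ and $2^j<1/s$ is at most $2/s$. Together with the concavity of $\Psi$, this yields
\begin{equation}\label{eq:sum}
\sum_{j\geq k}h_j\leq8\Psi(2^{-k})\leq32\Psi(2^{-k-2}).
\end{equation}

\emph{Step 4. Induction.} Put $t_k\coloneqq-\sum_{j>k}h_j$. We claim that $u\leq t_k$ a.e.\ on $\Omega_k$. This is trivial for $k=0$. Let $k\geq1$ and assume the claim for $k-1$. By \eqref{eq:normal}, \eqref{eq:geom} and \eqref{eq:sum}, we have $\tr u_0\leq t_{k-1}$ a.e.\ on $\partial\Omega\setminus\overline{\ball^k}$. By \eqref{eq:vk}, the set $\Omega_k\cap\{v_{\ball^k}\geq h_k\}$ is contained in $\Omega_{k-1}$, where $u\leq t_{k-1}$ a.e. Lemma \ref{lem:compare} gives $u\leq t_{k-1}+h_k=t_k$ a.e.\ on $\Omega_k$, as claimed. Since all $t_k$ are negative, the proposition follows.
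\end{proof}

\begin{corollary}\label{cor:coarea}
Let $K\subset\R$ be compact with $\Lm^1(K)>0$, and let $Y\colon K\to\R$ be continuous. Suppose that $(Y(t),t)$ is steep for $u_0$ for every $t\in K$. Put
\[
m\coloneqq Y_\#(\Lm^1\mres K),\qquad\mathfrak m\coloneqq(\Lm^{n-1}\otimes m)\mres\Omega.
\]
Then $\mathfrak m\neq0$, and every $\bv$-minimizer $u$ has the following properties.
\begin{enumerate}
\item\label{it:cj} If $Y$ is constant, then $\D^ju\neq0$.
\item\label{it:cc} If $Y$ is injective and $\Lm^1(Y(K))=0$, then $|\D^cu|\geq\mathfrak m$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each hyperplane $\{x_n=Y(t)\}$ meets the open set $\Omega$, and so $\mathfrak m\neq0$. The set $\{u=t\}$ is $\Lm^n$-null for all but countably many $t$. By Proposition \ref{prop:flat}, the set $\{u>t\}$ therefore agrees with $\Omega\cap\{x_n>Y(t)\}$ up to a null set for a.e.\ $t\in K$. The coarea formula gives, for every Borel set $A\subset\Omega$,
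\[
|\D u|(A)\geq\int_K\Hm^{n-1}(A\cap\{x_n=Y(t)\})\dif t=\mathfrak m(A).
\]
In case \ref{it:cj}, $|\D u|$ thus charges a hyperplane, which only the jump part can do.

In case \ref{it:cc}, $m$ has no atoms and $\mathfrak m$ is concentrated on the $\Lm^n$-null set $Z\coloneqq\R^{n-1}\times Y(K)$. The function $x\mapsto m((-\infty,x_n))$ is continuous, belongs to $\bv(\Omega)$ and has the derivative $e_n\mathfrak m$, which is therefore a pure Cantor part. In particular, $\mathfrak m$ vanishes on sets which are $\sigma$-finite for $\Hm^{n-1}$, such as $J_u$. It follows that
\[
\mathfrak m(A)=\mathfrak m((A\cap Z)\setminus J_u)\leq|\D u|((A\cap Z)\setminus J_u)\leq|\D^cu|(A).\qedhere
\]
\end{proof}

\subsection{Smooth data}
Condition \eqref{eq:steep} is compatible with smooth data if $\partial\Omega$ has very flat contact with the hyperplanes. The idea of using flat contact to make the datum smooth is taken from De Filippis \cite{DF}, where it is applied to a single hyperplane.

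\begin{proof}[Proof of Theorems \ref{thm:radial}\ref{it:radneg} and \ref{thm:main}\ref{it:smooth}]
For $F_\mu$, we have $f'(\infty)-f'(t)\leq C(1+t)^{1-\mu}$, so that $\mathcal I(f)<\infty$ if $\mu>3$. It thus suffices to prove Theorem \ref{thm:radial}\ref{it:radneg}.

\emph{Step 1. A flat profile.} Let $K_1\subset[\frac14,\frac13]$ be compact and nowhere dense with $\Lm^1(K_1)>0$. Put $K_2\coloneqq[\frac12,\frac34]$ and $K\coloneqq K_1\cup K_2$. The function
\[
\vartheta(d)\coloneqq\tfrac12\max\{s\in[0,1]\colon\Psi(s)\leq d\},\qquad d\geq0,
\]
is non-decreasing, is positive for $d>0$, and satisfies $\Psi(2\vartheta(d))\leq d$. Choose non-zero functions $\chi_j\in\hold_c^\infty(\R\setminus K;[0,1])$, $j\geq1$, such that the sets $\{\chi_j>0\}$ cover $\R\setminus K$. Define
\[
\chi\coloneqq\sum_{j\geq1}2^{-j}\min\big\{\|\chi_j\|_{\hold^j}^{-1},\,\vartheta(\dist(\spt\chi_j,K))\big\}\,\chi_j,\qquad Y(t)\coloneqq\int_0^t\chi(s)\dif s.
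\]
Then $\chi$ is smooth, vanishes exactly on $K$, and satisfies $0\leq\chi\leq\vartheta(\dist(\cdot,K))$. Hence $Y$ is smooth and non-decreasing, with $\sgn Y(t)=\sgn t$. It is constant on $K_2$ and injective on $K_1$, and $\Lm^1(Y(K_1))\leq\int_{K_1}\chi\dif s=0$. For $t\in K$ and $s\in[-1,1]$, we have $|Y(s)-Y(t)|\leq2\vartheta(|s-t|)$, and so
\begin{equation}\label{eq:Yflat}
\Psi(|Y(s)-Y(t)|)\leq|s-t|.
\end{equation}

\emph{Step 2. The domain and the datum.} Write $x=(x',x_n)$ and consider
\[
\Theta\colon\mathbb S^{n-1}\to\R^n,\qquad\Theta(x',s)\coloneqq(x',Y(s)).
\]
This map is injective, because $x'$ determines $|s|$ and $Y(s)$ determines $\sgn s$. It is also an immersion. Indeed, the differential of $(x',s)\mapsto(x',Y(s))$ is invertible if $s\notin K$. If $s\in K$, its kernel is $\R e_n$, which is not tangent to the sphere since $s\neq0$. Thus $\Theta$ is a smooth embedding. Its image is the boundary of the bounded domain
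\[
\Omega\coloneqq\Big\{x\in\R^n\colon|x'|<1,\ Y\big(-\sqrt{1-|x'|^2}\big)<x_n<Y\big(\sqrt{1-|x'|^2}\big)\Big\},
\]
which is therefore smooth. Define $u_0(\Theta(x',s))\coloneqq C_\Omega s$. This is a smooth function on $\partial\Omega$, and we extend it to $u_0\in\hold^\infty(\overline\Omega)$.

\emph{Step 3. Conclusion.} Let $t\in K$. Then $(0,Y(t))\in\Omega$. By \eqref{eq:Yflat} and the monotonicity of $Y$, the pair $(Y(t),C_\Omega t)$ is steep for $u_0$. We apply Corollary \ref{cor:coarea} to the function $Y(\cdot/C_\Omega)$, once on $C_\Omega K_2$ and once on $C_\Omega K_1$. It follows that every $\bv$-minimizer $u$ satisfies $\D^ju\neq0$ and $\D^cu\neq0$.

Finally, choose a ball $\ball$ with $\overline\ball\cap\overline\Omega=\emptyset$ and a number $h>\max_{\overline\Omega}v_\ball$. Lemma \ref{lem:compare}, applied to $\pm u$ with $t=C_\Omega$, shows that $u$ is bounded.
\end{proof}

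\subsection{Singular sets of maximal dimension}
It remains to place the flat level sets over a Cantor set which is as large as Theorem \ref{thm:main}\ref{it:dim} permits.

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:sharp}]
Put $b\coloneqq\frac{\mu-3}{\mu-1}\in(0,1)$. For $F_\mu$, normalized as above, we have $\kappa(s^2)\leq Cs^{-2/(\mu-1)}=Cs^{b-1}$. Hence $\Psi(d)\leq C_\mu d^b$ for all $d\geq0$. After a translation, we may assume that $[0,\delta_0]^n\subset\Omega$ for some $\delta_0\in(0,1)$.

\emph{Step 1. The Cantor set.} Put
\[
\delta_k\coloneqq\delta_0\big(2^{-k}(k+1)^{-2}\big)^{1/b},\qquad k\geq0,
\]
so that $\delta_{k+1}<\delta_k/2$. Starting from $[0,\delta_0]$, we successively replace each interval of length $\delta_k$ by the two closed intervals of length $\delta_{k+1}$ at its ends. This produces a compact null set $E$. Let $m$ be the probability measure on $E$ which gives mass $2^{-k}$ to each of the $2^k$ intervals of generation $k$. Define
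\[
\widehat m\coloneqq m+b\,C_\Omega C_\mu\dist(\cdot,E)^{b-1}\Lm^1.
\]
An interval of length $d$ which does not meet $E$ has $\widehat m$-measure at most $Cd^b$. Summing over the gaps, we see that an interval of generation $k$ has $\widehat m$-measure at most
\[
2^{-k}+C\sum_{j\geq k}2^{j-k}\delta_j^b\leq C2^{-k}.
\]
Now let $I$ be any interval of length $d\in[\delta_{k+1},\delta_k)$. It meets at most two intervals of generation $k$, and its remainder consists of at most three intervals which do not meet $E$. For every $0<\beta<b$, we have $2^{-k}\leq C_\beta\delta_{k+1}^\beta$, and therefore
\begin{equation}\label{eq:frostman}
m(I)\leq\widehat m(I)\leq C(2^{-k}+d^b)\leq C_\beta d^\beta.
\end{equation}

\emph{Step 2. The datum.} Let $g\colon\R\to\R$ be a primitive of $\widehat m$. It is strictly increasing and, by \eqref{eq:frostman}, locally of class $\hold^{0,\beta}$ for all $0<\beta<b$. By the trace theorem, there is $u_0\in\sobo^{1,1}(\Omega)$ with $\tr u_0(x)=g(x_n)$. If $y\in E$, then $\dist(s,E)\leq|s-y|$ for all $s$, and so
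\[
|g(y')-g(y)|\geq C_\Omega C_\mu|y'-y|^b\geq C_\Omega\Psi(|y'-y|)\qquad\text{for all }y'\in\R.
\]
Thus $(y,g(y))$ is steep for $u_0$ for every $y\in E$.

\emph{Step 3. Conclusion.} Put $K\coloneqq g(E)$ and $Y\coloneqq g^{-1}|_K$. Then $Y_\#(\Lm^1\mres K)=\widehat m\mres E=m$, and in particular $\Lm^1(K)=1$. By Corollary \ref{cor:coarea}\ref{it:cc}, every $\bv$-minimizer $u$ satisfies
\[
|\D^cu|\geq\mathfrak m=(\Lm^{n-1}\otimes m)\mres\Omega\neq0.
\]
Hence $\mathfrak m$ is concentrated on $\Sigma_u$. By \eqref{eq:frostman}, we have $\mathfrak m(\ball_r(x))\leq C_\beta r^{n-1+\beta}$ for all $x$, all small $r$ and all $0<\beta<b$. The mass distribution principle gives
\[
\dim_{\Hm}\Sigma_u\geq n-1+b=n-\frac2{\mu-1}.
\]
The reverse inequality follows from Theorem \ref{thm:main}\ref{it:dim}.
\end{proof}

\begin{remark}
Three points are not settled here. First, the bound of Theorem \ref{thm:main}\ref{it:dim} is shown to be optimal only for $\mu>3$. Second, Theorem \ref{thm:main}\ref{it:sob} is qualitative, and does not provide the higher gradient integrability which is known in the ranges treated in \cite{Bil02,BS,BGS}. Third, the divergence of $\int_0^\infty\sqrt{\omega_F}\dif t$ is sufficient for $\sobo^{1,1}$-regularity whenever \eqref{eq:H} holds, but we have proved its necessity only for strictly convex radial integrands.
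\end{remark}

\end{document}
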